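\documentclass[a4paper]{article}
\title{Non-classical families for $\mathrm{SL}_3$ with infinitely many classical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{mdef}{Definition}[section]
\newtheorem{mnot}[mdef]{Notation}
\newtheorem*{mrem}{Remark}
\newtheorem*{mrems}{Remarks}
\theoremstyle{plain}
\newtheorem{mthm}[mdef]{Theorem}
\newtheorem*{mthmintro}{Theorem}
\newtheorem{mlem}[mdef]{Lemma}
\newtheorem{mprop}[mdef]{Proposition}
\newtheorem{mcla}[mdef]{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\roi}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
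\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cdisc}{\mathbf{B}}
\newcommand{\odisc}{\mathbf{B}^{\circ}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\wotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\maketitle

\begin{abstract}
A Hida family for $\SL_3$ either lies over the pure weights or contains only finitely many cuspidal classical points of a given level. We show that this dichotomy fails for non-ordinary families. For $p\geq 11$, we find irreducible components of the eigenvariety for $\SL_3$ that do not lie over the pure weights, and yet contain infinitely many cuspidal classical points. These points are critical slope refinements of symmetric squares, and we prove that most such refinements lie on finitely many components. The same results hold for $\GL_2$ over an imaginary quadratic field. Both follow from a general finiteness theorem for the components of a partially ordinary eigenvariety.
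\end{abstract}

\section*{Introduction}
\subsection*{Background}
A classical eigenclass of small slope in the cohomology of an arithmetic group lifts to overconvergent cohomology. For congruence subgroups of $\SL_3(\Z)$, such lifts were studied by Pollack and Pollack \cite{PP09} in the ordinary case, and by Williams \cite{Wil16} in the non-ordinary case. The overconvergent eigenclasses of finite slope are the points of an eigenvariety (see \cite{Urb11}, \cite{Han17}), and one would like to know how the classical points sit inside it.

Since $\SL_3(\mathbb{R})$ has no discrete series, the answer is very different from that for modular forms. Weight space has dimension two, and the eigenvariety is a curve near its cuspidal points. The weight of a cuspidal class is always \emph{pure}, that is, of the form $(k,0,-k)$ up to twist, and the pure weights form a second curve. Say that a component of the eigenvariety is pure if all of its weights are. The symmetric square of a Coleman family is pure, and cuspidal classical points can accumulate only on pure components.

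Ash, Pollack and Stevens \cite{APS08} gave examples of ordinary classes for $\SL_3$ that lie in no family with a dense set of classical points, and conjectured that this is the case for every class that is not essentially self-dual. Over an imaginary quadratic field, Calegari and Mazur \cite{CM09} found a Hida family with only finitely many classical points, and Serban \cite{Ser22} proved further finiteness results of this kind. For ordinary components and a fixed level there is a simple dichotomy. The algebraic weights lie in a compact set, and a Hida family is finite over weight space, so either the component is pure or it has finitely many cuspidal classical points.

In this paper, we show that there is no such dichotomy in positive slope.

\begin{mnot}\label{intronot}
\begin{itemize}
\item[(i)] Let $p\geq 11$, and let $f$ be a $p$-ordinary newform of weight $k_0+2$ and level $\Gamma_0(N_0)$, with $p\nmid N_0$. Suppose that $\mathrm{ad}^0\overline{\rho}_f$ is absolutely irreducible, and that $k_0\equiv a \pmod{p-1}$ for some $2\leq a\leq p-5$.
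\item[(ii)] Let $\mathcal{K}$ be the set of integers $k>0$ with $k\equiv k_0\pmod{2(p-1)}$. For $k\in\mathcal{K}$, let $\mathcal{F}_k$ be the set of ordinary newforms of weight $k+2$, level dividing $N_0$ and trivial character whose residual representation is $\overline{\rho}_f$. This set is non-empty by Hida theory \cite{Hid86}.
\item[(iii)] For $h\in\mathcal{F}_k$, let $\alpha_h$ and $\beta_h$ be the roots of the Hecke polynomial at $p$, with $\alpha_h$ a unit. Let $x_h$ be the point of the eigenvariety for $\SL_3$ given by $\mathrm{Sym}^2h$ and the ordering $(\alpha_h^2,\beta_h^2,\alpha_h\beta_h)$ of its Frobenius eigenvalues. Precise definitions are in Sections \ref{eigenvarieties} and \ref{classical}.
\end{itemize}
\end{mnot}

Our main result, Theorem \ref{main}, is the following.

\begin{mthmintro}
There are finitely many irreducible components $Z_1,\dots,Z_m$ of the eigenvariety for $\SL_3$, and a subset $\mathcal{K}'\subset\mathcal{K}$ of relative density at least $1-2/p$, such that
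\begin{itemize}
\item[(a)] each $Z_i$ is a curve that is not pure, and
\item[(b)] $x_h\in Z_1\cup\cdots\cup Z_m$ for all $k\in\mathcal{K}'$ and $h\in\mathcal{F}_k$.
\end{itemize}
In particular, there is an irreducible component that is not pure and that contains infinitely many cuspidal classical points, all of Iwahori level at $p$.
\end{mthmintro}

For example, this applies in tame level one with $f=\Delta$ and $p=17$. We prove the same statement for Bianchi modular forms when $p$ splits. There, the conclusion is that a component that does not lie over the parallel weights can contain infinitely many classical points.

\begin{mrems}
\begin{itemize}
\item[(i)] The operators $U_{p,1}$ and $U_{p,2}$ have slopes $0$ and $k+1$ at $x_h$. These points therefore lie exactly on the boundary of the small slope range of \cite{Wil16}.
\item[(ii)] We neither prove nor disprove the conjecture of \cite{APS08}, which concerns dense sets of classical points. The cuspidal classical points of $Z_i$ form a discrete set. What we show is that rigidity cannot be strengthened to finiteness on whole components.
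\end{itemize}
\end{mrems}

The closest earlier result is the theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ23} that the eigencurve has finitely many components with a given, suitably generic, residual representation. They deduce this from their proof of the ghost conjecture of Bergdall and Pollack \cite{BP19}. Their argument concerns finitely generated projective modules over the Iwasawa algebra of $\GL_2(\Zp)$, whereas the module that arises from $\SL_3$ is torsion. We use their local ghost theorem as an input, together with results of Pa\v{s}k\={u}nas \cite{Pas13} and of Dospinescu, Pa\v{s}k\={u}nas and Schraen \cite{DPS23}, \cite{DPS25}. Our conditions on $p$ and $a$ come from these inputs. Non-generic cases of the ghost theorem have recently been treated in \cite{Wan26}, but we do not pursue them.

\subsection*{Summary of argument}
We borrow from \cite{Wil16} the idea of treating the two Hecke operators at $p$ one at a time. Taking the ordinary part of completed cohomology for $U_{p,1}$ gives a representation of the Levi subgroup $\GL_2(\Qp)$. The resulting curve has a $\GL_2$-weight $w$ and a central weight $\tau$. It also carries a function $F$, which vanishes where the local two-dimensional Galois parameter is reducible. The points $x_h$ are zeros of $F$, and their slopes tend to infinity. There are then three steps.
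\begin{itemize}
\item[(i)] The main difficulty is that $\tau$ might escape to the boundary of weight space as $w$ moves in a small disc. To control this, we factor $F$ into a raising and a lowering operator, and show that near a Diophantine weight there is a gap in the possible values of $|F|$, uniformly in the slope. The gap cuts out an open and closed part of the curve that contains the points $x_h$, and on which $\tau$ is bounded.
\item[(ii)] We show that every component of this part has a point of bounded slope. If the least slope of a component were large, then it would have to drop on the way to a suitable integer weight, and this contradicts the maximum principle. Hence there are finitely many components.
\item[(iii)] If one of these components were pure, we would obtain a Banach representation with an infinitesimal character that is too large.
\end{itemize}

\subsection*{Structure}
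Section \ref{setup} contains the statement of the general finiteness theorem, and Section \ref{proof} contains its proof. In Section \ref{eigenvarieties} we check its hypotheses for the eigenvarieties of $\SL_3$ and of $\GL_2$ over an imaginary quadratic field. In Section \ref{classical} we construct the points $x_h$ and deduce the main results.

\section{Setup}\label{setup}
Let $p\geq 11$, and let $L/\Qp$ be a finite extension containing $p^{1/2}$, with ring of integers $\roi$ and residue field $\mathbb{F}$. We enlarge $L$ whenever we need to make a point rational. The valuation $v$ is normalised by $v(p)=1$. Write $\cdisc$ and $\odisc$ for the closed and open unit discs.

Let $G=\GL_2(\Qp)$ and $K_0=\GL_2(\Zp)$. Let $B$ be the upper-triangular Borel subgroup, $I\subset K_0$ the corresponding Iwahori subgroup, and $I_1$ its pro-$p$ Sylow subgroup. Fix a character $\zeta:\Qp^\times\to\roi^\times$ of finite order prime to $p$. Throughout the first two sections, all modules have central character $\zeta$. Fix also a character $\varepsilon$ of $I/I_1$ that agrees with $\zeta$ on $\Zp^\times$.

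\subsection{Overconvergent forms}
\begin{mdef}
For $w\in\cdisc$, let $\A_w$ be the Banach space of analytic functions on the disc $|z|\leq p^{1/2}$. We let $\gamma=\sm{a}{b}{c}{d}\in I$ and $\pi=\sm{1}{0}{0}{p}$ act by
\[
\gamma f(z)=\varepsilon(\gamma)\left\langle\frac{a^2}{\det\gamma}\right\rangle^{w/2}\left(1+\frac{cz}{a}\right)^{w}f\left(\frac{b+dz}{a+cz}\right),\qquad \pi f(z)=f(pz),
\]
where $\langle\cdot\rangle$ is projection to $1+p\Zp$. For a compact $G$-module $N$, let $\mathcal{S}_w(N)$ be the space of continuous $I$-equivariant maps $N\to\A_w$. It carries the operator
\[
(U_p\Phi)(n)=\sum_{b=0}^{p-1}g_b\Phi(g_b^{-1}n),\qquad g_b=\sm{1}{0}{pb}{1}\pi .
\]
\end{mdef}

Write $N^*=\Hom_{\mathrm{cts}}(N,L)$. A form $\Phi$ gives a locally analytic vector $n\mapsto\Phi(n)(0)$ in $N^*$, fixed by the lower unipotent matrices in $I$. In this way eigenforms of finite slope correspond to eigenvectors in the Jacquet module of \cite{Eme06b}; compare \cite[\S3]{Loe11}. We normalise the Casimir operator so that it acts on $\A_w$ by $(w+1)^2$.

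\subsection{Generic blocks}
Fix a block of mod $p$ representations of $G$ that consists of two irreducible principal series $\Pi_1$ and $\Pi_2$, with $K_0$-socles
\[
\sigma_1=\mathrm{Sym}^{a}\otimes{\det}^{b},\qquad \sigma_2=\mathrm{Sym}^{p-3-a}\otimes{\det}^{a+b+1},\qquad 2\leq a\leq p-5 .
\]
We call such a block \emph{generic}. Let $\mathfrak{C}$ be the category of compact $\roi$-modules with $G$-action whose Pontryagin duals are locally admissible and lie in this block. Let $P_i$ be the projective envelope of $\Pi_i^\vee$ in $\mathfrak{C}$.

\begin{mprop}[{\cite[\S\S7--8]{Pas13}}]\label{paskunas}
\begin{itemize}
\item[(i)] The centre of $\mathfrak{C}$ is $R=\roi\ps{X,Y,F}$, and $\mathrm{End}(P_i)=R$. The $R$-modules $\Hom(P_2,P_1)$ and $\Hom(P_1,P_2)$ are generated by injective maps $\varphi_{12}$ and $\varphi_{21}$, both of whose composites are equal to $F$.
\item[(ii)] The cokernels $M_1=P_1/\varphi_{12}P_2$ and $M_2=P_2/\varphi_{21}P_1$ are dual to the universal principal series deforming $\Pi_1$ and $\Pi_2$. Thus
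\[
M_i=\roi\ps{K_0}\wotimes_{\roi\ps{B(\Zp)}}\roi\ps{X,Y},
\]
and $B(\Qp)$ acts on $1\otimes 1$ by a universal character. The variable $X$ deforms the value of this character at $\pi$, and $Y$ deforms its restriction to $B(\Zp)$.
\end{itemize}
\end{mprop}

The ring $R$ is also the fixed-determinant deformation ring of a two-dimensional representation of $\mathrm{Gal}(\overline{\Q}_p/\Qp)$, and $F$ generates the reducibility ideal. Let $\XX$ be its rigid generic fibre, and let $\Theta\in\roi(\XX)$ be the square of the difference of the Sen weights.

\begin{mprop}[\cite{DPS25}]\label{casimir}
Let $N\in\mathfrak{C}$ be finitely generated over $\roi\ps{K_0}$. The action of $R$ on the locally analytic vectors of $N^*$ extends to $\roi(\XX)$, and the Casimir operator acts on these vectors as $\Theta$.
\end{mprop}

\begin{mrem}
This is the criterion of \cite{DPS25} applied to the modules $P_i$. Polynomial functions are dense in the locally analytic functions on $K_0$, so the identity can be tested on locally algebraic vectors. On these $R$ acts through crystalline deformation rings by \cite{Pas15}, and there it holds. For the extension of the action, see also \cite[\S3.1]{BHS17}.
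\end{mrem}

\subsection{The finiteness theorem}
\begin{mnot}\label{data}
Suppose that we are given:
\begin{itemize}
\item[(i)] an object $N$ of $\mathfrak{C}$ with a commuting action of $\roi\ps{T}$, finitely generated over $\roi\ps{T}\ps{K_0}$;
\item[(ii)] a reduced rigid space $\CC$, equidimensional of dimension one, with a morphism $\rho:\CC\to\XX$ and a finite morphism
\[
(w,\tau,\alpha):\CC\longrightarrow\cdisc\times\odisc\times\Gm .
\]
\end{itemize}
Suppose that for each $x\in\CC$ there is a non-zero form in $\mathcal{S}_{w(x)}(N)$ on which $R$, $T$ and $U_p$ act by $\rho(x)$, $\tau(x)$ and $\alpha(x)$. We call $v(\alpha(x))\geq 0$ the \emph{slope} of $x$.
\end{mnot}

By Nakayama's lemma, $\Hom(P_1\oplus P_2,N)$ is finitely generated over $R\ps{T}$. Let $S\subset\XX\times\odisc$ be the generic fibre of its support. This is the set of pairs $(\rho,\tau)$ that have a non-zero eigenspace in $N^*$. Put $S_0=S\cap\{F=0\}$. Then $(\rho,\tau)$ maps $\CC$ to $S$, and Proposition \ref{casimir} gives
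\begin{equation}\label{theta}
\Theta=(w+1)^2\quad\text{on }\CC .
\end{equation}

\begin{mdef}
We say $\kappa\in\Zp$ is \emph{Diophantine} if $v(\kappa+1-(p-1)l)\leq|l|$ for every $l\in\Z$, where $|l|$ is the usual absolute value.
\end{mdef}

The remaining elements of $\Zp$ have measure at most $1/p+2\sum_{l\geq1}p^{-l-1}<2/p$.

\begin{mthm}\label{finiteness}
Let $g\in\roi(\odisc)$, let $\kappa$ be Diophantine, and let $\xi_0=(\rho_0,\tau_0)\in S_0$ satisfy $\Theta(\rho_0)=(\kappa+1)^2$. Suppose that
\begin{itemize}
\item[(a)] $\xi_0$ is an isolated point of $S_0\cap\{\Theta=\Theta(\rho_0)\}$, and
\item[(b)] $\xi_0$ is an isolated point of $S_0\cap\{\tau=\tau_0\}$.
\end{itemize}
Then there are a neighbourhood $\mathcal{N}$ of $(\kappa,\xi_0)$ and finitely many irreducible components of $\CC$, on none of which $w-g(\tau)$ vanishes identically, with the following property. Their union contains every $x\in\CC$ of positive slope such that
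\[
F(x)=0,\qquad (w,\rho,\tau)(x)\in\mathcal{N},\qquad (\rho,\tau)(x)\neq\xi_0 .
\]
\end{mthm}

The content of the theorem is that no upper bound on the slope of $x$ is imposed.

\section{Proof of Theorem \ref{finiteness}}\label{proof}

\subsection{Factoring the reducibility function}
The space $\A_w$ has orthonormal basis $e_j=(p^{1/2}z)^j$, for $j\geq0$. The matrices $\sm{1}{b}{0}{1}$ and $\sm{1}{0}{pb}{1}$ act as $\exp(b\ee)$ and $\exp(b\ff)$, where
\[
\ee\, e_m=p^{1/2}m\,e_{m-1},\qquad \ff\, e_{m-1}=p^{1/2}(w+1-m)\,e_m .
\]
The eigenspaces of the diagonal Teichm\"uller matrices are the closed spans of the $e_j$ with $j$ in a given class modulo $p-1$.

Call an operator $E$ \emph{small} if its matrix satisfies $v(E_{ij})\geq\frac13\max(1,|i-j|)$. Small operators are closed under sums, products and limits. We have $v((n+1)!)\leq n/(p-1)$, and diagonal matrices in $I_1$ act diagonally with entries congruent to $1$ modulo $p$. It follows that the augmentation ideal of $\roi\ps{I_1}$ acts by small operators. Call an operator \emph{almost diagonal} if it has the form $A(1+E)$, with $A$ diagonal with unit entries and $E$ small. Such operators form a group.

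\begin{mlem}\label{factor}
Let $c\in\odisc$, and put $V_i=\mathcal{S}_w(P_i/(X-c))$.
\begin{itemize}
\item[(i)] As a $K_0$-module, $P_i/(X-c)$ is a projective envelope of $\sigma_i^\vee$.
\item[(ii)] There are classes $j,j'$ modulo $p-1$, with $j$, $j'$, $j-1$, $j'+1$ distinct, such that $V_1$ is identified with the part of $\A_w$ in the classes $j,j'$, and $V_2$ with the part in the classes $j-1,j'+1$.
\item[(iii)] Up to almost diagonal operators on both sides, the map $\varphi_{12}^*:V_1\to V_2$ is $\ee$ on the class $j$ and $\ff$ on the class $j'$. Likewise $\varphi_{21}^*:V_2\to V_1$ is $\ff$ on the class $j-1$ and $\ee$ on the class $j'+1$.
\end{itemize}
\end{mlem}

\begin{proof}
The module $P_i$ is projective among $K_0$-modules with central character $\zeta$, by \cite[\S5]{Pas13}. If a Serre weight $\sigma$ occurs in the socle of $P_i^\vee$, then $\Pi_i$ is a constituent of a finite length quotient of the compact induction of $\sigma$, and so $\sigma=\sigma_i$. As $\sigma_1\neq\sigma_2$, the map $P_i\to M_i$ is an isomorphism on $K_0$-cosocles. The cosocle of $M_i$ is $\mathbb{F}\ps{X}\otimes\sigma_i^\vee$. Hence $P_i$ is the completed tensor product of $\roi\ps{X}$ with a projective envelope of $\sigma_i^\vee$, which proves (i).

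For a character $\chi$ of $I/I_1$, let $Q_\chi$ be its projective envelope over $\roi\ps{X}\ps{I}$. The projective envelope of $\sigma_i^\vee$ for $\GL_2(\mathbb{F}_p)$ has dimension $2p$, and we get
\[
P_i|_I=Q_{\chi_i}\oplus Q_{\chi_i'},
\]
where $\chi_i$ and $\chi_i'$ are the two extreme weights of $\sigma_i^\vee$. These four characters are distinct, by the formulae for $\sigma_1$ and $\sigma_2$. Since $\Hom_I(Q_\chi/(X-c),\A_w)$ is the $\chi$-eigenspace of $\A_w$, each $V_i$ is a sum of two classes, and the four classes are distinct. The off-diagonal entries of an automorphism of $Q_{\chi_i}\oplus Q_{\chi_i'}$ lie in the augmentation ideal of $I_1$, and its diagonal entries are unit scalars modulo this ideal. Such an automorphism therefore acts on $V_i$ by an almost diagonal operator.

By the Bruhat decomposition, $M_i|_I=M_i^+\oplus M_i^-$. Here $M_i^+$ is a cyclic module, obtained from one of the $Q_\chi$ by making the generator invariant under the upper unipotent subgroup of $I$. The module $M_i^-$ is obtained in the same way from the lower unipotent subgroup. The augmentation ideal of the upper unipotent subgroup is generated by
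\[
\sum_{b\in\mu_{p-1}}b^{-1}\sm{1}{b}{0}{1},\qquad\text{which acts on $\A_w$ as }\quad (p-1)\,\ee\sum_{n\geq0}\frac{\ee^{(p-1)n}}{((p-1)n+1)!}.
\]
This generator is an eigenvector for the Teichm\"uller matrices, and it acts as $\ee$ times an almost diagonal operator. The same holds for the lower unipotent subgroup and $\ff$. Multiplication by these two generators gives a minimal projective resolution of $M_i$ over $\roi\ps{X}\ps{I}$. Proposition \ref{paskunas} gives another one, so the two are isomorphic.

Thus, up to almost diagonal operators, each of $\varphi_{12}^*$ and $\varphi_{21}^*$ is $\ee$ on one class and $\ff$ on the other. Name the classes of $V_1$ so that $\varphi_{12}^*$ is as in (iii). Then those of $V_2$ are $j-1$ and $j'+1$. If $\varphi_{21}^*$ were $\ee$ on the class $j-1$, we would have $j-2\equiv j'$, and the two classes of $V_2$ would be equal. So it is as stated.
\end{proof}

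\begin{mlem}\label{reducible}
Let $x\in\CC$.
\begin{itemize}
\item[(i)] If $F(x)\neq0$, then $\mathcal{S}_{w(x)}(P_1)$ contains an eigenform for $R$ and $U_p$ with eigenvalues $\rho(x)$ and $\alpha(x)$.
\item[(ii)] If $F(x)=0$ and $w(x)\notin\Z$, then $x$ has slope zero.
\end{itemize}
\end{mlem}

\begin{proof}
Compose an eigenform for $x$ with a suitable map $P_i\to N$. This gives a non-zero eigenform $\Phi$ on $P_1$ or $P_2$. If $F(x)\neq0$ and $\Phi$ is defined on $P_2$, then $\Phi\varphi_{21}\neq0$, since $\Phi\varphi_{21}\varphi_{12}=F(x)\Phi$. This proves (i).

If $F(x)=0$, then either $\Phi$ factors through one of the $M_i$, or its composite with $\varphi_{12}$ or $\varphi_{21}$ is non-zero and does so. We may thus assume that $\Phi$ is defined on $M_i$. As $w\notin\Z$, the operator $\ff$ is injective, so $\Phi$ vanishes on $M_i^-$. It sends the generator $n=1\otimes1$ of $M_i^+$ to the kernel of $\ee$, that is, to a non-zero constant. Now
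\[
(U_p\Phi)(n)(0)=\sum_{b=0}^{p-1}\Phi\left(\sm{1}{0}{-b}{1}\pi^{-1}n\right)(0).
\]
The vector $\pi^{-1}n$ is a unit multiple of $n$, and for $b\neq0$ the argument of $\Phi$ lies in $M_i^-$. So the eigenvalue of $U_p$ is a unit.
\end{proof}

\subsection{A gap in the spectrum}
\begin{mprop}\label{gap}
Let $\kappa$ be Diophantine, and let $s\geq0$ be an integer. There is no $x\in\CC$ with $v(w(x)-\kappa)\geq s+1$ and $s+1<v(F(x))<s+2$.
\end{mprop}

\begin{proof}
Suppose there is such a point, and put $w=w(x)$, $t=F(x)/p$ and $V=v(t)$, so that $s<V<s+1$. By Lemma \ref{reducible}, $t$ is an eigenvalue of $p^{-1}\varphi_{21}^*\varphi_{12}^*$ on $V_1$, for some $c$.

Let $\mathcal{M}$ be the set of integers $m\geq0$ in the classes $j$ and $j'+1$. For each $m\in\mathcal{M}$, one of $e_m$ and $e_{m-1}$ lies in $V_1$ and the other lies in $V_2$. (If $0\in\mathcal{M}$, adjoin a vector $e_{-1}$, use the same formulae for $\ee$ and $\ff$, and extend the almost diagonal operators by the identity. Since $\ee e_0=0$, the number $t$ remains an eigenvalue.) In this way we index the bases of both spaces by $\mathcal{M}$. By Lemma \ref{factor}, our operator is conjugate to
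\[
\mathrm{diag}(b_m)\,(1+E)^{-1}\,\mathrm{diag}(a_m)\,(1+E')^{-1}.
\]
Here, up to units, $(a_m,b_m)$ is $(m,w+1-m)$ on the first class and $(w+1-m,m)$ on the second. After the change of index, the $(m,m')$ entries of $E$ and $E'$ have valuation at least $\frac16\max(1,|m-m'|)$. So there are null sequences $\mathbf{x}=(x_m)\neq0$ and $\mathbf{y}=(y_m)$ with
\begin{equation}\label{system}
a_mx_m-y_m=(E\mathbf{y})_m,\qquad b_my_m-tx_m=t(E'\mathbf{x})_m .
\end{equation}
We rule this out by introducing weights, as in the Combes--Thomas estimate for Schr\"odinger operators. Put
\[
\ell_m=\min(v(a_m),V),\qquad u_m=V-\min(v(b_m),V).
\]

\begin{mcla}
There are real numbers $h_m$ with $\ell_m\leq h_m\leq u_m$ and $|h_m-h_{m'}|\leq|m-m'|/7$.
\end{mcla}

\begin{proof}
Take $h_m=\sup_{m'}(\ell_{m'}-|m-m'|/7)$. We must check that $\ell_m-u_{m'}\leq|m-m'|/7$ for all $m,m'$. The left-hand side is at most $i=\min(v(a_m),v(b_{m'}),V)$.

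If $m$ and $m'$ lie in different classes, then $v(m-m')\geq i$ and $m\neq m'$. Hence $|m-m'|\geq p^{\lceil i\rceil}\geq7i$. If they lie in the same class, then $v(w+1-(p-1)l)\geq i$ for $l=\pm(m-m')/(p-1)$. As $i<s+1$, we may replace $w$ by $\kappa$ here. The Diophantine condition then gives $i\leq|l|\leq|m-m'|/10$.
\end{proof}

Let $\mu$ be the least of all the numbers $v(x_m)$ and $v(y_m)-h_m$. Denote the two expressions in (\ref{system}) by $r_m$ and $r_m'$. Since $\frac17<\frac16$, we have
\[
v(r_m)>\mu+h_m,\qquad v(r_m')>\mu+V .
\]
Eliminating, we find
\[
(a_mb_m-t)x_m=b_mr_m+r_m',\qquad (a_mb_m-t)y_m=tr_m+a_mr_m' .
\]
The Diophantine condition at $l=0$ shows that $w+1$ is a unit, so one of $a_m$ and $b_m$ is a unit. Moreover $v(a_mb_m)$ is either an integer or at least $s+1$, so it is not $V$. Therefore
\[
d_m:=v(a_mb_m-t)=\min(v(a_mb_m),V)=\ell_m+V-u_m .
\]
Using $\ell_m\leq h_m\leq u_m$, we obtain
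\begin{align*}
v(x_m)&>\mu+\min(v(b_m)+h_m,V)-d_m\geq\mu,\\
v(y_m)&>\mu+V+\ell_m-d_m=\mu+u_m\geq\mu+h_m
\end{align*}
for every $m$. This contradicts the definition of $\mu$.
\end{proof}

\subsection{Descending to bounded slope}
We now state what we need from \cite{LTXZ22} and \cite[\S2]{LTXZ23}. Our weight $w=k$ is their weight $k+2$, and their coordinate on weight space is $e^{pw}-1$. Attached to $\sigma_1$ and $\varepsilon$ are a progression $k_l=k_\varepsilon+(p-1)l$, for $l\geq0$, and integers
\[
d_l=2l+O(1),\qquad d_l^{\mathrm{ur}}=\frac{2l}{p+1}+O(1).
\]
These are the dimensions of the spaces of classical forms of weight $k_l$ and levels $I$ and $K_0$. The \emph{ghost series} is $1+\sum_{n\geq 1}g_n(w)t^n$, where
\[
g_n(w)=\prod_{l\geq0}\left(e^{pw}-e^{pk_l}\right)^{m_n(l)},\qquad m_n(l)=\max\left(0,\min(n-d_l^{\mathrm{ur}},\,d_l-d_l^{\mathrm{ur}}-n)\right).
\]
Let $s_1(w)\leq s_2(w)\leq\cdots$ be the slopes of its Newton polygon. Then:
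\begin{itemize}
\item[(G1)] If $P$ is a $G$-module whose restriction to $K_0$ is a projective envelope of $\sigma_1^\vee$, the slopes of $U_p$ on $\mathcal{S}_w(P)$ are the $s_n(w)$. This is the local ghost theorem.
\item[(G2)] For each $n$, the set of $w$ with $s_n(w)=s_{n+1}(w)$ is a finite union of closed discs. This is their description of the vertices in terms of near-Steinberg ranges.
\item[(G3)] At $w=k_l$, at least $d_l-d_l^{\mathrm{ur}}$ slopes are at most $(k_l+1)/2$. Indeed, newforms have slope $k_l/2$, and oldforms come in pairs whose slopes add up to $k_l+1$.
\end{itemize}

\begin{mprop}\label{descent}
Let $\kappa\in\Zp$, let $r\geq1$ be an integer, and let $U$ be the disc $v(w-\kappa)\geq r$. There is a constant $C_U$ with the following property. Let $Z\subset U\times\Gm$ be an irreducible closed curve on which $v(\alpha)\geq0$. Suppose that $v(\alpha)$ is one of the $s_n(w)$ at all but countably many of its points. Then $Z$ has a point with $v(\alpha)\leq C_U$.
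\end{mprop}

\begin{proof}
Put $t=\alpha^{-1}$. On each polydisc $U\times\{|t|\leq p^n\}$ the curve $Z$ has an equation that equals $1$ at $t=0$, because Tate algebras are factorial. The ratio of two consecutive equations is a unit on the smaller polydisc, equal to $1$ at $t=0$, so these equations converge. Hence $Z$ is the zero set of an entire series $1+\sum c_n(w)t^n$ over $U$.

Fix a large $k=k_l\in U$. For real $\delta\geq r$, let $v_\delta$ be the Gauss valuation of the disc $v(w-k)\geq\delta$. Let $s_n[\delta]$ be the slopes of the ghost series with respect to $v_\delta$, and put
\[
\sigma[\delta]=\min_n v_\delta(c_n)/n ,
\]
the least slope of $Z$. These functions of $\delta$ are continuous and piecewise affine, with rational coefficients. By the maximum principle $\sigma[\delta]$ is non-decreasing. The values at $\delta=r$ do not depend on $k$.

Let $n$ be the number of slopes at $w=k$ that are at most $(k+1)/2$, so that $s_n(k)<s_{n+1}(k)$.

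\begin{mcla}\label{barrier}
If $\sigma[r]\leq s_n[r]$, then $\sigma[r]\leq(k+1)/2$.
\end{mcla}

\begin{proof}
Let $\delta$ be rational. Any finite part of either Newton polygon for $v_\delta$ is attained at all points of the disc $v(w-k)\geq\delta$ outside finitely many residue classes. Hence $\sigma[\delta]$ is one of the $s_i[\delta]$. None of the discs in (G2) contains $k$, so each meets at most one of these residue classes. Hence also $s_n[\delta]<s_{n+1}[\delta]$.

By continuity and piecewise linearity, for all real $\delta\geq r$ the open interval $(s_n[\delta],s_{n+1}[\delta])$ is non-empty and does not contain $\sigma[\delta]$. So the inequality $\sigma\leq s_n$ at $r$ persists for all $\delta$. Thus $\sigma[r]\leq\sigma[\delta]\leq s_n[\delta]$, and the right-hand side tends to $s_n(k)\leq(k+1)/2$ as $\delta\to\infty$.
\end{proof}

It remains to estimate $s_n[r]$. The valuation $v_r(e^{pw}-e^{pk_l})$ is periodic in $l$, with mean $\beta=1+p^{-1}+\cdots+p^{-r}$. Up to a bounded error, the graph of $m_i(l)$ as a function of $l$ is a triangle with base $[\frac{p+1}{2p}i,\frac{p+1}{2}i]$ and height $\frac{p-1}{p+1}i$. Therefore
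\[
v_r(g_i)=\beta\frac{(p-1)^2}{4p}i^2+O(i),\qquad\text{and so}\qquad s_i[r]=\beta\frac{(p-1)^2}{2p}i+O(\sqrt{i}).
\]
By (G3) we have $n\geq 2pk/(p^2-1)-O(1)$. As $\beta\geq(p+1)/p$, we get
\[
s_n[r]\geq(1-1/p)k-O(\sqrt{k})\geq 3k/4
\]
for $k$ large in terms of $U$. By Claim \ref{barrier}, $\sigma[r]$ lies in none of the intervals $((k+1)/2,3k/4]$. As $k$ runs through an arithmetic progression, these intervals cover all sufficiently large real numbers. So $\sigma[r]$ is bounded independently of $Z$.
\end{proof}

\subsection{The Casimir function is not constant}
\begin{mlem}\label{nonconstant}
Let $\tau_0\in\odisc$. Then $\Theta$ is not constant on any one-dimensional irreducible component of $S\cap\{\tau=\tau_0\}$.
\end{mlem}

\begin{proof}
Such a component is the generic fibre of $\mathrm{Spf}\,R/J$ for a prime ideal $J$, by \cite[\S2.3]{Con99}. Suppose $\Theta$ is constant on it. By Proposition \ref{casimir}, the admissible Banach representation $W=(N/(J,T-\tau_0))^*$ then has an infinitesimal character. By \cite{DPS23}, an admissible Banach representation of $\GL_2(\Qp)$ with an infinitesimal character has Gelfand--Kirillov dimension at most one. Multiplicity is additive, so there is a bound on the number of infinite-dimensional steps in a chain of closed subrepresentations of $W$.

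On the other hand, each of the infinitely many points of the component has a non-zero eigenspace in $W$. These eigenspaces are infinite-dimensional, since the block contains no finite-dimensional representation. Their partial sums give chains of arbitrary length, a contradiction.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{finiteness}]
Put $S_g=S\cap\{\Theta=(g(\tau)+1)^2\}$. By (b), the space $S\cap\{\tau=\tau_0\}$ has dimension at most one at $\xi_0$. By Lemma \ref{nonconstant}, $S_g\cap\{\tau=\tau_0\}$ then has dimension at most zero there, and so $S_g$ has dimension at most one at $\xi_0$.

Using this and (a), choose a closed polydisc $D_2\subset\XX\times\odisc$ centred at $\xi_0$ such that:
\begin{itemize}
\item[(1)] $\xi_0$ is the only point of $S\cap D_2$ at which $F$ and $\Theta-(\kappa+1)^2$ both vanish;
\item[(2)] on each irreducible component of $S_g\cap D_2$, either $F$ vanishes identically or it has no zero other than $\xi_0$.
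\end{itemize}
Let $D_1$ be a concentric closed polydisc of strictly smaller radius. The closed shell between $D_1$ and $D_2$ is a finite union of affinoids. By (1) and the maximum principle, there is an integer $s\geq0$ such that
\begin{equation}\label{shell}
\min\left(v(F),\,v(\Theta-(\kappa+1)^2)\right)\leq s
\end{equation}
at every point of $S$ in this shell. Let $U$ be the disc $v(w-\kappa)\geq s+1$, let $\mathcal{N}=U\times D_1$, and put
\[
\CC'=\{x\in\CC:(w,\rho,\tau)(x)\in\mathcal{N},\ v(F(x))\geq s+2\}.
\]
All of the points in the statement of the theorem lie in $\CC'$.

\begin{mcla}
The morphism $(w,\alpha):\CC'\to U\times\Gm$ is finite.
\end{mcla}

\begin{proof}
Let $x\in w^{-1}(U)$. By Proposition \ref{gap}, either $v(F(x))\leq s+1$ or $v(F(x))\geq s+2$. In the second case $(\rho,\tau)(x)$ is not in the shell, by (\ref{theta}) and (\ref{shell}). So $\CC'$ and its complement in $w^{-1}(U)$ are both defined by weak inequalities, and $\CC'$ is open and closed in $w^{-1}(U)$. It is therefore finite over $U\times\odisc\times\Gm$. The function $\tau$ takes $\CC'$ into a closed subdisc of $\odisc$, and the claim follows.
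\end{proof}

\begin{mcla}
The curve $\CC'$ has finitely many irreducible components. Any component on which $F$ vanishes identically has slope zero everywhere.
\end{mcla}

\begin{proof}
The image of a component $Z$ is an irreducible closed curve in $U\times\Gm$ on which $v(\alpha)\geq0$. It is not a whole fibre $\{w\}\times\Gm$, so $w$ is not constant on it. If $F=0$ on $Z$, then the slope is zero wherever $w\notin\Z$, by Lemma \ref{reducible}(ii), and hence everywhere.

Otherwise $F$ has countably many zeros on $Z$. At every other point the slope is one of the $s_n(w)$, by Lemma \ref{reducible}(i), Lemma \ref{factor}(i) and (G1). Proposition \ref{descent} then applies. So in both cases $Z$ meets $\CC'\cap\{0\leq v(\alpha)\leq C_U\}$. This is an affinoid open subspace of $\CC'$, and it meets only finitely many components.
\end{proof}

Finally, let $x$ be as in the theorem, and let $Z$ be a component of $\CC'$ through $x$. Suppose $w=g(\tau)$ on $Z$. By (\ref{theta}), $Z$ maps into an irreducible component of $S_g\cap D_2$. The function $F$ vanishes at the image of $x$, which is not $\xi_0$. By (2), it vanishes on all of $Z$. Then $x$ has slope zero, a contradiction. The theorem follows on taking the components of $\CC$ that contain these finitely many curves $Z$.
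\end{proof}

\section{Eigenvarieties for $\SL_3$ and $\GL_2\times\GL_2$}\label{eigenvarieties}

\subsection{Notation}
Keep Notation \ref{intronot}. We work modulo the centre, and treat two groups $\mathbf{G}$ together.
\begin{itemize}
\item[(A)] $\mathbf{G}=\PGL_3/\Q$, whose group of integral points is $\SL_3(\Z)$. The operators $U_{p,1}$ and $U_{p,2}$ are given by $\mathrm{diag}(1,p,p)$ and $\mathrm{diag}(1,1,p)$. The centraliser $M$ of the first matrix is identified with $\GL_2(\Qp)$ by $g\mapsto\mathrm{diag}(1,g)$. The derivative of a weight is a triple $(\lambda_1,\lambda_2,\lambda_3)$ with sum zero, and the weight is \emph{pure} if $\lambda_2=0$. We put $\nu=3$.
\item[(B)] $\mathbf{G}=\mathrm{Res}_{K/\Q}\PGL_2$, where $K$ is an imaginary quadratic field in which $p=\mathfrak{p}\overline{\mathfrak{p}}$ splits. We take $U_{p,1}=U_{\mathfrak{p}}$ and $U_{p,2}=U_{\overline{\mathfrak{p}}}$, so that $M=\Qp^\times\times\PGL_2(\Qp)$. The derivative of a weight is a pair $(k_{\mathfrak{p}},k_{\overline{\mathfrak{p}}})$, and the weight is \emph{pure} if $k_{\mathfrak{p}}=k_{\overline{\mathfrak{p}}}$. We put $\nu=2$.
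\end{itemize}
In both cases $\nu$ is the virtual cohomological dimension of the arithmetic subgroups of $\mathbf{G}$, and these groups have no $p$-torsion.

For $h\in\mathcal{F}_k$, let $\pi_h$ be the adjoint lift \cite{GJ78} of $h$ in case (A), and its base change to $K$ in case (B). It is cuspidal of weight $(k,0,-k)$ or $(k,k)$ respectively. The conductors of the $\pi_h$ are bounded, so we may fix a tame level at which they all occur. They all give rise to the same maximal ideal $\mathfrak{m}$ of the Hecke algebra away from $p$ and the level. The Galois representation attached to $\mathfrak{m}$ is absolutely irreducible.

Let $\mathcal{Y}$ be the locally symmetric space of this tame level and of Iwahori level $\mathrm{Iw}$ at $p$. Let $\HH$ be the continuous dual of $\h^\nu(\mathcal{Y},\roi\ps{\mathrm{Iw}})_{\mathfrak{m}}$. By Poincar\'e duality, this is the $\mathfrak{m}$-part of completed cohomology with compact support in the lowest possible degree. It is an admissible unitary Banach representation of $\mathbf{G}(\Qp)$ \cite{Eme06a}. We form Jacquet modules and ordinary parts using invariants under lower unipotent matrices.

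\begin{mdef}
Let $\mathcal{J}$ be the coherent sheaf, on the character variety of the diagonal torus of $\mathbf{G}(\Qp)$, dual to the Jacquet module of the locally analytic vectors in $\HH$. The \emph{eigenvariety} $\E$ is the reduced relative spectrum of the Hecke algebra acting on $\mathcal{J}$.
\end{mdef}

This can also be described by overconvergent cohomology. Let $\D_\Omega$ be the module of distributions over an affinoid $\Omega$ in weight space. The functor $\h^\nu$ is right exact, so
\[
\h^\nu(\mathcal{Y},\D_\Omega)=\h^\nu(\mathcal{Y},\roi\ps{\mathrm{Iw}})\otimes_{\roi\ps{\mathrm{Iw}}}\D_\Omega .
\]
Consequently $\mathcal{J}$ is given locally by the modules $\h^\nu(\mathcal{Y},\D_\Omega)^{\leq n}_{\mathfrak{m}}$, where $\leq n$ denotes the part of slope at most $n$. In case (A), this is the degree studied in \cite{PP09}.

\subsection{Dimensions}
We use one fact about classical cohomology. If $\lambda$ is a dominant algebraic weight that is not pure, then
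\begin{equation}\label{purity}
\h^*(\mathcal{Y},V_\lambda(L))_{\mathfrak{m}}=0 .
\end{equation}
Indeed, there is no cuspidal cohomology in weight $\lambda$. By \cite{Fra98}, the remaining eigensystems come from proper Levi subgroups, and so have reducible Galois representations.

The next lemma uses a standard argument; compare \cite{Han17} and Newton's appendix to it.

\begin{mlem}\label{CM}
Near any point of algebraic weight, $\mathcal{J}$ is the cokernel of an injective endomorphism of a finite free module over weight space. In particular, it is Cohen--Macaulay of dimension one there.
\end{mlem}

\begin{proof}
The mod $p$ completed cohomology of $\mathbf{G}$ has no $\mathfrak{m}$-part in degrees below $\nu-1$. In degree zero this is clear. In case (A), the congruence subgroup property \cite{BMS67} shows that classes of degree one come from characters of the tame level group, and their eigensystems are again sums of characters. By the Hochschild--Serre spectral sequence, the same vanishing holds for any finite $\roi\ps{\mathrm{Iw}}$-module of coefficients. Passing to a limit, it holds for $\D_\lambda$ at every weight $\lambda$.

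Let $\Omega$ be a small connected neighbourhood of the given weight. The groups $\h^*(\mathcal{Y},\D_\Omega)^{\leq n}_{\mathfrak{m}}$ are computed by a perfect complex whose fibres have cohomology only in degrees $\nu-1$ and $\nu$. After shrinking $\Omega$, this is a map between two finite free modules. Now $\Omega$ contains non-pure dominant weights for which the slope $n$ is small. At such a weight the complex is exact, by the control theorem (\cite{Urb11}, \cite{Han17}) and (\ref{purity}). So the two modules have the same rank, and the map is injective.
\end{proof}

\subsection{The partially ordinary part}\label{partial}
Let $\Ord(\HH)$ be the ordinary part of $\HH$ for $U_{p,1}$, in the sense of \cite{Eme10}. It is an admissible unitary Banach representation of $M$. Let $1+T$ be the action, on its dual, of $\mathrm{diag}(1,e^p,e^p)$ in case (A), and of $\mathrm{diag}(e^p,1)$ at $\mathfrak{p}$ in case (B).

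In case (B), the group $G$ acts through $\PGL_2(\Qp)$, and we take $\zeta=1$. In case (A), pass to a direct summand on whose dual the centre of $M$ has a single residual character, with Teichm\"uller lift $\zeta$. The action $z\mapsto\zeta(z)^{-1}z$ of the centre is pro-$p$, so it has a canonical square root $\psi$. Twisting by $\psi^{-1}\circ\det$ gives an action of $G$ with central character $\zeta$. The twist changes neither the action of $\SL_2(\Qp)$ nor any slope.

Fix a generic block, and let $N$ be the corresponding summand of the compact dual of $\Ord(\HH)$. It satisfies Notation \ref{data}(i).

The part of the Jacquet module of $\HH$ on which $U_{p,1}$ has slope zero is the Jacquet module of the $M$-representation $\Ord(\HH)$. Here one inclusion holds by definition. For the other, a locally analytic vector of $\Ord(\HH)$ is locally analytic for $\mathbf{G}(\Qp)$: under the adjunction of \cite{Eme10}, it is the image of a locally analytic function in the parabolic induction. Thus $N$ determines a direct summand of $\mathcal{J}$, on which $R$ acts.

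Let $\E^+$ be the reduced relative spectrum of the algebra generated by the Hecke operators and by $X$, $Y$ and $F$ on this summand. It is finite over $\E$, and it has a morphism $\rho$ to $\XX$. We restrict to the open subspace where the $G$-weight has tame part $\varepsilon$ and parameter $w\in\cdisc$. Let $\tau$ and $\alpha$ be the eigenvalues of $T$ and $U_p$. Then
\[
(w,\tau,\alpha):\E^+\longrightarrow\cdisc\times\odisc\times\Gm
\]
is finite. Indeed, $\E^+$ is finite over the character variety, and the one remaining coordinate, the eigenvalue of $U_{p,1}$, has absolute value one.

By Lemma \ref{CM}, every irreducible component of $\E$ or $\E^+$ through a point of algebraic weight is a curve. Let $\CC$ be the union of these components of $\E^+$. It satisfies Notation \ref{data}(ii). A point of $\CC$ has pure weight exactly when $w=g(\tau)$, where
\begin{equation}\label{g}
g(\tau)=-\frac{\log(1+\tau)}{p}\ \text{ in case (A)},\qquad g(\tau)=\frac{2\log(1+\tau)}{p}\ \text{ in case (B)}.
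\end{equation}

\begin{mlem}\label{S0}
The space $S_0$ has dimension at most one.
\end{mlem}

\begin{proof}
Let $(\rho,\tau)\in S_0$, and take an irreducible closed $G$-subrepresentation $W$ of the corresponding eigenspace in $N^*$. As in the proof of Lemma \ref{reducible}(ii), the vanishing of $F$ gives a non-zero map from some $M_i$ to the dual of $W$. So $W$ maps non-trivially to the unitary principal series given by $M_i$ at $\rho$. This principal series is irreducible, and is therefore isomorphic to $W$.

It follows that $\HH$ contains a vector that is ordinary for the Borel subgroup. For each $i$, its weight determines and is determined by $(Y(\rho),\tau)$, and its $U_p$-eigenvalue determines $X(\rho)$. The Borel-ordinary part of $\HH$ is dual to a finitely generated module over the Iwasawa algebra of weight space. This module is torsion, by Hida's control theorem and (\ref{purity}). So $(Y(\rho),\tau)$ lies on a curve, and each point of this curve allows only finitely many values of $X(\rho)$.
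\end{proof}

\section{Classical points on non-pure components}\label{classical}

\subsection{The points $x_h$}
Let $h\in\mathcal{F}_k$, with $k\in\mathcal{K}$. The locally algebraic vectors of $\HH$ contain the tensor product of $\pi_{h,p}$ with the algebraic representation of the corresponding weight \cite{Eme06a}. The representation $\pi_{h,p}$ is an irreducible unramified principal series, and each of its refinements gives a point of $\E$. Exactly two refinements have slope zero for $U_{p,1}$. Up to a common twist, they are as follows.
\[
\begin{array}{c|c|c}
\text{case (A)}&\text{case (B)}&\text{slope of }U_{p,2}\\ \hline
(\alpha_h^2,\ \alpha_h\beta_h,\ \beta_h^2)&\alpha_h\text{ at }\mathfrak{p},\ \alpha_h\text{ at }\overline{\mathfrak{p}}&0\\
(\alpha_h^2,\ \beta_h^2,\ \alpha_h\beta_h)&\alpha_h\text{ at }\mathfrak{p},\ \beta_h\text{ at }\overline{\mathfrak{p}}&k+1
\end{array}
\]
We define $x_h\in\E$ to be the point given by the second row.

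\begin{mlem}\label{points}
There is a choice of $\zeta$, $\varepsilon$ and generic block, independent of $h$, for which each $x_h$ lifts to a point $x_h^+\in\CC$ with
\[
w=g(\tau)=k,\qquad F=0,\qquad v(\alpha)=k+1 .
\]
The point $\xi_h=(\rho,\tau)(x_h^+)\in S_0$ is a continuous function of $(k,\alpha_h)$.
\end{mlem}

\begin{proof}
The eigenvectors for the two refinements above lie in one locally algebraic $M$-subrepresentation $W_h$ of $\Ord(\HH)$. Up to twist, $W_h$ is the tensor product of $\mathrm{Sym}^k$ with an unramified principal series whose parameters have ratio $\alpha_h/\beta_h$. As $k>0$, it is irreducible.

The first eigenvector is ordinary for the Borel subgroup. By the adjunction of \cite{Eme10}, it lies in a unitary continuous principal series contained in $\Ord(\HH)$, and hence so does all of $W_h$. The inducing character is the product of an algebraic character depending on $k$ and an unramified character depending on $\alpha_h$. Its reduction is independent of $h$, because $k\equiv k_0\pmod{2(p-1)}$ and the reduction of $\alpha_h$ is determined by $\overline{\rho}_f$. The reduction of the principal series has socle a twist of $\mathrm{Sym}^a$, with $a$ as in Notation \ref{intronot}. So it lies in a generic block.

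By Proposition \ref{paskunas}(ii), the ring $R$ acts on this principal series through the point of $R/F$ given by the inducing character. The second eigenvector now defines $x_h^+$, with the stated properties.
\end{proof}

\subsection{Summary of results}
\begin{mthm}\label{main}
Let $p$ and $f$ be as in Notation \ref{intronot}, and let $\E$ be the eigenvariety in either case (A) or case (B). There are finitely many irreducible components $Z_1,\dots,Z_m$ of $\E$, and a subset $\mathcal{K}'\subset\mathcal{K}$ of relative density at least $1-2/p$, such that
\begin{itemize}
\item[(a)] each $Z_i$ is a curve that is not pure, and
\item[(b)] $x_h\in Z_1\cup\cdots\cup Z_m$ for all $k\in\mathcal{K}'$ and $h\in\mathcal{F}_k$.
\end{itemize}
In particular, one of the $Z_i$ contains cuspidal classical points of a set of weights $k$ of positive upper density.
\end{mthm}

\begin{proof}
Hida's ordinary Hecke algebra for $\GL_2/\Q$ is finite over weight space. Its reduced quotient is \'etale away from finitely many weights. So, for all but finitely many $\kappa\in\Zp$, the numbers $\alpha_h$ with $h\in\mathcal{F}_k$ and $k$ near $\kappa$ are the values at $k$ of finitely many continuous functions. By Lemma \ref{points}, as $k\to\kappa$ the points $\xi_h$ approach a finite subset $\Xi_\kappa$ of the closed set $S_0$. Each point of $\Xi_\kappa$ satisfies
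\[
\Theta=(\kappa+1)^2,\qquad g(\tau)=\kappa .
\]

Suppose that a point of $\Xi_\kappa$ fails one of the conditions (a) and (b) of Theorem \ref{finiteness}. By Lemma \ref{S0}, it then lies on an irreducible component of $S_0$ on which $\Theta$ or $\tau$ is constant. There are only countably many components, so this happens for only countably many $\kappa$.

Call $\kappa$ \emph{good} if it is Diophantine, is not an integer, and is none of these exceptions. Let $\kappa$ be good, and apply Theorem \ref{finiteness} at each point of $\Xi_\kappa$, with $g$ as in (\ref{g}). The points $x_h^+$ have positive slope and are zeros of $F$. Also $\xi_h\notin\Xi_\kappa$, since $k\neq\kappa$. We obtain a disc $U_\kappa$ around $\kappa$, and finitely many non-pure components of $\CC$ that contain $x_h^+$ whenever $k\in U_\kappa$. Discard any that contain no such point. Each of the others maps into an irreducible component of $\E$ through some $x_h$. This component is not pure, and it is a curve by Lemma \ref{CM}.

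The good $\kappa$ have measure greater than $1-2/p$. So they contain a compact set of measure at least $1-2/p$, and this set is covered by finitely many of the discs $U_\kappa$. Let $\mathcal{K}'$ be the set of elements of $\mathcal{K}$ in these discs. As $\mathcal{K}$ is equidistributed in $\Zp$, the set $\mathcal{K}'$ has relative density at least $1-2/p$. The last assertion follows from the pigeonhole principle.
\end{proof}

\end{document}
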